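\documentclass[a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\setlist[enumerate]{leftmargin=28pt,label={\rm(\Alph*)}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SQ}{\mathcal{Q}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MSL}{\mathrm{MSL}}
\newcommand{\MML}{\mathrm{MML}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Pic}{\mathrm{Pic}}
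\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\id}{\mathrm{id}}

\title[Special linear cobordism by cycles and boundaries]{A geometric description of special linear algebraic cobordism: Cycles and boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We present special linear algebraic cobordism, with the Hopf element inverted, by generators and relations. This is done for every smooth quasi-projective variety in characteristic zero, in all degrees and twists. The generators are projective morphisms from smooth varieties with a square root of the relative canonical bundle. The only relation is that a smooth divisor along which such a square root degenerates is zero. As applications, the bordism ring of varieties with a theta characteristic is a polynomial ring over the Witt ring, and Balmer's Witt groups are generated by pushforwards of forms of rank one. The same cycles also generate before the Hopf element is inverted.
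\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cobordism has a geometric and a homotopical definition, and Thom's theorem says that they agree. In algebraic geometry this is known for the analogue of complex cobordism. Levine and Morel \cite{LM} built a theory out of projective morphisms, Levine and Pandharipande \cite{LP} simplified its relations, and Levine \cite{Lev} identified it with $\MGL^{2*,*}$ in characteristic zero.

Hermitian $K$-theory, Witt theory and Chow--Witt theory have Thom classes only for bundles with an orientation of the determinant. The cobordism theory that governs them is the spectrum $\MSL$ of Panin and Walter \cite{PW}. Its difference from $\MGL$ is measured by the localization $\MSL[\eta^{-1}]$ at the Hopf element, and much is known about both on the homotopical side. Ananyevskiy \cite{AnaW} recovered Witt groups from $\MSL[\eta^{-1}]$. Bachmann and Hopkins \cite{BHop} computed its coefficient ring. Levine, Yang and Zhao \cite{LYZ} and Zolotarev \cite{Zol} studied $\MSL^{2*,*}(k)$. The infinite loop spaces of $\MSL$ were described in \cite{EHKSY} by finite derived schemes, up to motivic localization.

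The problem of describing these groups by smooth varieties and geometric relations has, to our knowledge, remained open, even over a point. The methods used for $\MGL$ do not apply. There is no formal group law, and restriction to an open subset is not surjective, so one has to understand the connecting homomorphism of the localization sequence.

This paper solves the problem for $\MSL[\eta^{-1}]$. Our starting point is the description of the connecting homomorphism in Hermitian $K$-theory by Huang and Xie \cite[Section 7]{HX}, which builds on Balmer and Calm\`es \cite{BC}. If a form of rank one degenerates along a smooth divisor $D$, then its boundary is $\eta$ times the class of $D$. Once $\eta$ is invertible, such a divisor behaves like the boundary of a manifold. We take this as a definition.

Let $X$ be a smooth variety with a line bundle $L$. An \emph{orientation} of a line bundle is an isomorphism with the square of a line bundle. A \emph{cycle} is a projective morphism $f\colon Y\to X$ with $Y$ smooth, together with an orientation of $\omega_f\otimes f^*L^{-1}$. A \emph{bordism} is a projective morphism $g\colon W\to X$ with $W$ smooth, together with a smooth divisor $D\subset W$ and an orientation of $\omega_g(D)\otimes g^*L^{-1}$. By adjunction $D$ is a cycle, which we call the \emph{boundary} of $W$. Let $\Omega^n(X,L)$ be the Grothendieck group of cycles of codimension $n$ under disjoint union, modulo boundaries.

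\begin{theorem}\label{thm:main}
Let $X$ be a smooth quasi-projective variety over a field $k$ of characteristic zero, and let $L$ be a line bundle on $X$. For every $n\in\mathbb Z$, sending a cycle $f$ to $f_*(1)$ defines an isomorphism
\[
\theta\colon\Omega^n(X,L)\xrightarrow{\ \cong\ }\MSL[\eta^{-1}]^{2n,n}(X,L).
\]
\end{theorem}

Cycles also have classes in metalinear cobordism $\MML$, the variant of $\MSL$ in which determinants are squares instead of being trivial. The spectrum $\MSL$ is a retract of $\MML$, and the two agree after inverting $\eta$ (Lemma \ref{lem:mml}).

\begin{theorem}\label{thm:integral}
For $X$ and $L$ as above, the group $\MML^{2n,n}(X,L)$ is generated by the classes of cycles, and its $\eta$-power torsion is generated by the classes of boundaries. In particular, the images of the cycles generate $\MSL^{2n,n}(X,L)$.
\end{theorem}

Over a point, a cycle is a smooth projective variety with a theta characteristic. Combining Theorem \ref{thm:main} with known homotopical computations, we obtain the following.

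\begin{corollary}\label{cor:main}
Write $\Omega^*(X)=\Omega^*(X,\SO_X)$.
\begin{enumerate}
\item The bordism ring of smooth projective varieties with a theta characteristic is
\[\Omega^*(k)\cong W(k)[y_4,y_8,y_{12},\ldots],\qquad \dim y_{4i}=4i.\]
\item Balmer's Witt groups satisfy $W^*(X)\cong\Omega^*(X)\otimes_{\Omega^*(k)}W^*(k)$. Hence $W^n(X)$ is generated by the classes $f_*(1)$ of the cycles of codimension congruent to $n$ modulo $4$.
\item If $k=\mathbb R$, then $\Omega^n(X)[1/2]\cong\mathrm{MSO}^n(X(\mathbb R))[1/2]$.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{thm:main} is a Pontryagin--Thom construction. By duality, a cobordism class comes from a twisted cohomotopy class on $X\times G$ with $G$ projective. By the affine representability theorem of Asok, Hoyois and Wendt \cite{AHW}, that class is given by a morphism to a quadric, but only after passing to an affine bundle. Transversality then produces a smooth cycle which is not proper over $X$.

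The main geometric step, in Section \ref{sec:hi}, is to descend this cycle. We compactify it, so that its orientation degenerates along a singular divisor at infinity. We then correct the parity along that divisor by an elementary transformation of the universal quotient bundle, and take the zero locus of a section. A second parity argument, the blow-up splitting of \cite[Theorem 1.1(A)]{HX}, controls the $\eta$-torsion in Proposition \ref{prop:eta}.

Some of the ingredients have appeared in other settings. The residue was used as a boundary operator in the polar homology of Khesin and Rosly \cite{KR}. The passage between framed subvarieties and morphisms to quadrics, and the moving formula in Section \ref{sec:pt}, come from the theory of Euler class groups, cf.\ \cite{AF}. We use resolution of singularities and generic smoothness, so positive characteristic is not treated. We also do not determine the relations among cycles before $\eta$ is inverted.

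\vspace{0.5em}
\noindent\textbf{Convention}. The field $k$ has characteristic zero. A \emph{variety} is a smooth quasi-projective $k$-scheme of pure dimension, not necessarily connected. An \emph{affine bundle} is a torsor under a vector bundle. By Jouanolou's lemma, every variety has an affine bundle with affine total space. We often omit pullbacks of bundles from the notation. The standard identifications of determinants commute up to signs that depend only on ranks and dimensions. Changing the sign of an orientation negates a class in $\Omega$ and in $\MSL[\eta^{-1}]$. We write $\pm$ for these signs, whose values are never needed.

\section{Metalinear cobordism of varieties}

\subsection{Twisted cohomology}
Let $\one\in\SH(k)$ be the motivic sphere spectrum and let $T=\A^1/(\A^1-0)$. A point $\xi$ of the $K$-theory space $K(B)$ of a variety $B$ has a Thom spectrum $\Th(B;\xi)$, which is a compact object of $\SH(k)$. For $F\in\SH(k)$ we set
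\[F^\xi(B):=[\Th(B;-\xi),F],\qquad \pi^\xi(B):=\one^\xi(B).\]
These groups are invariant under affine bundles, and paths in $K(B)$ induce isomorphisms between them.

For a projective morphism $f\colon Y\to B$ of varieties, put $T_f=T_Y-f^*T_B$. There is a pushforward $f_*\colon F^{\xi+T_f}(Y)\to F^\xi(B)$. It satisfies the composition, projection and transversal base change formulas \cite{DJK}. For a closed immersion it is given by collapsing the complement and applying homotopy purity. If $G$ is a projective variety and $\zeta\in K(G)$, then Atiyah duality \cite{Hoy6} gives
\begin{equation}\label{eq:dual}
(\Th(G;\zeta)\wedge F)^\xi(B)\cong F^{\xi+\zeta+T_G}(B\times G).
\end{equation}
It takes the map of Thom spectra induced by a morphism $G\to G'$ to the pushforward.

We use the following known facts. Recall that $\Th(\PP^r;\SO(1))$ is the pointed space $\PP^{r+1}$.
\begin{enumerate}[label={\rm(H\arabic*)}]
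\item The spectrum $\Th(\PP^1;\SO(1)-1)$ is the cone of $\eta\colon\Sigma^{1,1}\one\to\one$. Its bottom cell is the fibre over a rational point.
\item The maps $\PP^{2a}_+\to\one$, and hence $\PP^\infty_+\to\one$, become equivalences after inverting $\eta$ \cite{AnaP}.
\item For a variety $B$, the group $\MGL^{p,q}(B)$ vanishes if $p>2q$, or if $p=2q$ and $q>\dim B$ \cite{Hoy}. The group $\MGL^{2*,*}(B)$ is generated by the classes of projective morphisms from varieties \cite{Lev}.
\end{enumerate}

\subsection{Thom spectra}
Let $K^\circ$ be the rank zero part of $K$, let $\Pic$ be the presheaf of Picard groupoids, and let $K^{SL}$ be the fibre of $\det\colon K^\circ\to\Pic$. Let $\SK$ be the fibre product of $\det$ and the squaring map $\Pic\to\Pic$. A point $(\zeta,M)$ of $\SK$ is thus a virtual bundle $\zeta$ of rank zero with an orientation $M^{2}\cong\det\zeta$. The standard maps $\Gr_\infty\to K^\circ$ and $\PP^\infty\to\Pic$ are motivic equivalences \cite[Section 4]{MV}.

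The Thom spectrum functor $\mathrm M$ of \cite[Section 16]{BH} is defined on presheaves over $K$ and extends $(B,\xi)\mapsto\Th(B;\xi)$. It is symmetric monoidal, preserves colimits and inverts motivic equivalences. We have $\MGL=\mathrm M(K^\circ)$ and $\MSL=\mathrm M(K^{SL})$. Define commutative ring spectra
\[\MML:=\mathrm M(\SK),\qquad \E:=\MML[\eta^{-1}].\]

Each point of $\SK(B)$ has a Thom class $\Th(B;\zeta)\to\MML$. These classes are natural and multiplicative. For an $\MML$-module $F$, put
\[F^n(B,L)=F^{2n,n}(B,L):=F^{L+n-1}(B).\]
If $\xi$ has rank $n$, an orientation of $\det\xi\otimes L^{-1}$ gives a Thom isomorphism $F^\xi(B)\cong F^n(B,L)$, compatible with paths, pullbacks and pushforwards. A projective morphism $f$ of relative dimension $d$ therefore induces $f_*\colon F^{n+d}(Y,\omega_f\otimes L)\to F^n(B,L)$. The unit of $\E$ induces
\[u\colon\pi^\xi(B)\to\E^n(B,\det\xi).\]

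We claim no novelty for the next lemma, cf.\ \cite{AnaSL,Hau}. It allows us to work with $\E$ in place of $\MSL[\eta^{-1}]$.

\begin{lemma}\label{lem:mml}
\begin{enumerate}
\item The map $K^\circ\to\SK$, $x\mapsto(x+\det x-1,\det x)$, is an equivalence.
\item We have $\MML\simeq\MSL\wedge\PP^\infty_+$, and the map $\MSL[\eta^{-1}]\to\E$ is an equivalence.
\item We have $\MML\wedge\Th(\PP^\infty;\SO(1)-1)\simeq\MGL\wedge\PP^\infty_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the map in (A) and the maps
\begin{align*}
K^{SL}\times\Pic&\to\SK,&(x,M)&\mapsto(x+M-M^{-1},M),\\
\SK\times\Pic&\to K^\circ\times\Pic,&(\zeta,M,A)&\mapsto(\zeta+A-1,M).
\end{align*}
The first two are maps over $\Pic$. The third is a map over $\Pic\times\Pic$, since $A=\det(\zeta+A-1)\otimes M^{-2}$. On fibres, each is a translation between two fibres of $\det$. So all three are equivalences. This proves (A), and (C) follows by applying $\mathrm M$.

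We also obtain $\MML\simeq\MSL\wedge\Th(\PP^\infty;\SO(1)-\SO(-1))$. The Thom spaces of a line bundle and of its inverse are naturally equivalent over the base, because both are the cofibre of the same $\mathbb G_m$-torsor. Thus the last factor is $\PP^\infty_+$, and (H2) gives (B).
\end{proof}

\subsection{On the Hopf element}
The following result compares cobordism with its $\eta$-localization. Related statements for $\MSL$ appear in \cite{Zol}.

\begin{proposition}\label{prop:eta}
Let $F$ be $\MML$ or $\MML\wedge\PP^\infty_+$. Then $F^\xi(B)\to F[\eta^{-1}]^\xi(B)$ is surjective, and its kernel is annihilated by $\eta$.
\end{proposition}
\begin{proof}
Put $C_r=F\wedge\Th(\PP^r;\SO(1)-1)$, so that $C_1=F/\eta$. We claim that
\begin{equation}\label{eq:van}
(\Sigma^iC_1)^\xi(B)=0\quad\text{for all $i>0$ and all $\xi$.}
\end{equation}
By Lemma \ref{lem:mml}(C), the spectrum $C_\infty$ is a sum of spectra $\Sigma^{2a,a}\MGL$. So the analogous groups for $C_\infty$ vanish by (H3). By compactness, it suffices to show that $C_1\to C_r$ is injective on these groups for every finite $r\ge2$.

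By \eqref{eq:dual}, the map in question is the pushforward along a line $\ell\colon\PP^1\to\PP^r$ in $\Sigma^iF$-cohomology, with $B$ as an extra factor. Modulo squares and $\det\xi$, the twist is $\SO(1)$ on the source and $\SO(r)$ on the target.

Let $b\colon\widetilde\PP\to\PP^r$ be the blow-up of a linear subspace of codimension two that misses the line. Let $D$ be its exceptional divisor, and let $a\colon\widetilde\PP\to\PP^1$ be the projection. The line lifts to a section $\tilde\ell$ of $a$, and $b^*\ell_*=\tilde\ell_*$ by base change. We have
\[a^*\SO(1)=b^*\SO(1)\otimes\SO(-D),\qquad\omega_{\widetilde\PP}=b^*\SO(-r-1)\otimes\SO(D).\]
Hence $\omega_a\otimes a^*\SO(1)\equiv b^*\SO(r)$ modulo squares, and $a_*$ is defined on the target of $b^*$. Since $a\tilde\ell=\id$, the composite $a_*b^*\ell_*$ is an isomorphism. This proves \eqref{eq:van}.

Now put $F_j=(\Sigma^{-j,-j}F)^\xi(B)$. The cokernel of $\eta\colon F_j\to F_{j+1}$ embeds in $(\Sigma^{j+1}C_1)^{\xi-j-1}(B)$, and its kernel is a quotient of $(\Sigma^jC_1)^{\xi-j-1}(B)$. So this map is surjective for $j=0$ and bijective for $j\geq1$. The colimit of the $F_j$ is $F[\eta^{-1}]^\xi(B)$.
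\end{proof}

\section{Cycles and boundaries}

\subsection{Rational orientations}
A \emph{rational orientation} of a line bundle $\Lambda$ on a variety is a rational section $s$, nonzero on every component, taken modulo squares of rational functions. Its \emph{ramification divisor} $D$ is the reduced sum of the prime divisors that have odd multiplicity in $\operatorname{div}(s)$. Such an $s$ is the same as an isomorphism class of orientations of $\Lambda(D)$, or equally of $\Lambda(-D)$. A bordism is therefore a projective morphism $g\colon W\to X$ with a rational orientation of $\omega_g\otimes L^{-1}$ whose ramification divisor is smooth. The boundary is oriented by the Poincar\'e residue.

If $(Y,s)$ is a cycle, then $(Y\times\PP^1,s\,dt/t)$ is a bordism, which shows that $[Y,-s]=-[Y,s]$. Hence every element of $\Omega^n(X,L)$ is the class of a single cycle.

An orientation of $L'\otimes L^{-1}$ identifies $\Omega^n(X,L)$ with $\Omega^n(X,L')$. Fibre products define pullbacks along smooth morphisms. Composition defines the pushforward $p_*\colon\Omega^{n+d}(X',\omega_p\otimes L)\to\Omega^n(X,L)$ along a projective morphism $p\colon X'\to X$ of relative dimension $d$. Both operations take bordisms to bordisms.

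\subsection{On the codimension one case}
The orientation of a cycle $f\colon Y\to X$ allows us to regard $1$ as an element of $\MML^0(Y,\omega_f\otimes L)$. The class of the cycle is $f_*(1)$. The next lemma is the counterpart for $\E$ of the codimension one formula in \cite[Section 7]{HX}; see also \cite{Hau}.

\begin{lemma}\label{lem:theta}
The class of a boundary vanishes in $\E^n(X,L)$.
\end{lemma}
\begin{proof}
Let $\iota\colon D\to W$ be the boundary of a bordism $g$. Its class is $g_*\iota_*(1)$, and $\iota_*(1)\in\E^1(W,\SO(D))$ is the Euler class of $\SO(D)$. After pullback to an affine bundle with affine total space, $\SO(D)$ is induced from $\SO(1)$ on some $\PP^{2a+1}$. By the Thom isomorphism, $\E^*(\PP^{2a+1},\SO(1))$ is the reduced cohomology of $\PP^{2a+2}$. This is zero by (H2).
\end{proof}

We thus have a homomorphism $\theta\colon\Omega^n(X,L)\to\E^n(X,L)$. It commutes with smooth pullbacks and projective pushforwards.

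\subsection{Euler cycles}
Let $g\colon W\to X$ be a projective morphism of varieties. Let $\SE$ be a vector bundle of \emph{even} rank $r>0$ on $W$, and let $s$ be an orientation of $\omega_g\otimes\det\SE\otimes L^{-1}$. For any line bundle $A$ we have
\[\det(\SE\otimes A)=\det\SE\otimes(A^{r/2})^2.\]
So $s$ makes the zero locus $Z(\sigma)$ of a transversal section $\sigma$ of $\SE\otimes A$ into a cycle over $(X,L)$. Such sections exist whenever $\SE\otimes A$ is globally generated, by Bertini's theorem.

\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item The class $e(W,\SE):=[Z(\sigma)]\in\Omega^*(X,L)$ depends neither on $A$ nor on $\sigma$. It is compatible with smooth pullbacks.
\item If $s$ is only a rational orientation, with smooth ramification divisor $D$, then $e(D,\SE|_D)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(A) Let $\sigma_0$ be a transversal section of $\SE\otimes A_0$. Fix $A_1$ and a finite-dimensional space of sections that generates $\SE\otimes A_1$. It suffices to prove $[Z(\sigma_0)]=[Z(\sigma_1)]$ for a general $\sigma_1$ in that space.

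Let $P\to W$ be the bundle of rank one quotients of $A_0\oplus A_1$, with its maps $x_i\colon A_i\to\SO(1)$. Put $S_0=\{x_1=0\}$ and $S_1=\{x_0=0\}$. The section $\sigma=x_0\sigma_0+x_1\sigma_1$ of $\SE\otimes\SO(1)$ restricts to $\sigma_i$ on $S_i\cong W$. It is transversal along $S_0$, because $\sigma_0$ is. For general $\sigma_1$, it is transversal on $P-S_0$ and on $S_1$ by Bertini's theorem.

The form $d\log(x_1/x_0)$ trivializes $\omega_{P/W}(S_0+S_1)$ and has opposite residues on $S_0$ and $S_1$. Since $r$ is even, it makes $Z(\sigma)$ a bordism whose boundary is $Z(\sigma_0)-Z(\sigma_1)$. Smooth pullbacks preserve transversality, which gives the last assertion.

(B) Choose a section $\sigma$ of some $\SE\otimes A$ that is transversal both on $W$ and on $D$. Then $Z(\sigma)$ is a bordism with boundary $Z(\sigma|_D)$.
\end{proof}

\section{Homotopy invariance}\label{sec:hi}

This section is devoted to the following theorem.

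\begin{theorem}\label{thm:hi}
Let $q\colon J\to B$ be an affine bundle over a variety.
\begin{enumerate}
\item The map $q^*\colon\Omega^n(B,L)\to\Omega^n(J,L)$ is an isomorphism.
\item If $\sigma$ is a section of $q$ and $Y\to J$ is a cycle transversal to $\sigma$, then $[Y]=\pm q^*[\sigma^{-1}Y]$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the inverse}
Suppose first that $J$ is a torsor under a bundle $\SV$ of even rank $r>0$. Write $J=\lambda^{-1}(1)$ for an extension
\[0\to\SV\to\widehat\SV\xrightarrow{\lambda}\SO_B\to0.\]
Let $P=\PP(\widehat\SV)$ be the bundle of lines and let $H=\PP(\SV)$, so that $J=P-H$. Let $\SQ=\widehat\SV/\SO(-1)$. The map $\SV\to\SQ$ is an isomorphism over $J$. Over $H$, the map $\lambda$ induces a surjection $\SQ|_H\to\SO_H$.

Let $Y\to J$ be a cycle. Since $\omega_q=\det\SV^{-1}$, its orientation $s$ is an orientation of $\omega_{Y/B}\otimes\det\SQ\otimes L^{-1}$. A \emph{completion} of $Y$ is a variety $W$, projective over $P$, such that $W\times_PJ=Y$ and $W-Y$ is a simple normal crossing divisor. Completions exist by resolution of singularities.

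On $W$, we view $s$ as a rational orientation of $\omega_{W/B}\otimes\det\SQ\otimes L^{-1}$. Its ramification divisor $D$ is reduced and is contained in $W-Y$, so it maps to $H$ as a scheme. Define
\[\SQ_D:=\ker(\SQ|_W\to\SQ|_D\to\SO_D).\]
This is a vector bundle of rank $r$ with determinant $\det\SQ\otimes\SO(-D)$. Therefore $s$ is an unramified orientation of $\omega_{W/B}\otimes\det\SQ_D\otimes L^{-1}$, and we may set
\[\tau(Y,W):=e(W,\SQ_D)\in\Omega^n(B,L).\]

\begin{lemma}\label{lem:tau}
The class $\tau(Y,W)$ is independent of $W$ and vanishes on boundaries. It defines a homomorphism $\tau\colon\Omega^n(J,L)\to\Omega^n(B,L)$, which commutes with smooth base change in $B$.
\end{lemma}
\begin{proof}
(i) Consider a bordism over $J$ with boundary $Y$. By resolution of singularities, it has a completion $\SW$ in which the closure $W$ of $Y$ is smooth and forms a simple normal crossing divisor together with the reduced preimage of $H$. We show that $\tau(Y,W)=0$ for any such $\SW$.

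The ramification divisor on $\SW$ has the form $W+\SD$, with $\SD$ lying over $H$. Taking the residue, we see that the ramification divisor of $Y$ in its completion $W$ is $D=\SD\cap W$. Since $\SD$ meets $W$ transversally, $\SQ_{\SD}|_W=\SQ_D$. The rational orientation of $\omega_{\SW/B}\otimes\det\SQ_{\SD}\otimes L^{-1}$ is ramified exactly along $W$. So $\tau(Y,W)=0$ by Lemma \ref{lem:euler}(B).

(ii) Let $W$ and $W'$ be two completions of a cycle $Y$. Both are dominated by a third, so we may assume that $W'\to W$ is a morphism. As $W$ is smooth, this morphism is the blow-up of an ideal $I$ which is trivial on $Y$. Let $\SW_0$ be the blow-up of $W\times\PP^1$ along $V(I)\times\{0\}$. Over $J$ it equals $Y\times\PP^1$, which is a bordism for the orientation $s\,dt/t$.

The closure of $Y\times\{\infty\}$ in $\SW_0$ is $W\times\{\infty\}$, and it has a product neighbourhood. The closure of $Y\times\{0\}$ is covered by the charts associated with local sections $a$ of $I$. These charts have coordinate rings $\SO_W[I/a][t/a]$. They form a line bundle over $W'$, whose zero section is the closure in question, and the map to $P$ factors through the projection to $W'$.

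Hence $\SW_0$ is smooth over $J$ and near these two closures. At all of these points, the two closures and the reduced preimage of $H$ form a simple normal crossing divisor. Choose a projective log resolution which is an isomorphism over the simple normal crossing locus \cite[Theorem 10.45]{Kol}. Applying (i) to it gives $\tau(Y,W')-\tau(Y,W)=0$.

It follows that $\tau$ is well defined. Completions, ramification divisors and Euler cycles are all preserved by smooth base change.
\end{proof}

\begin{lemma}\label{lem:section}
If $\sigma$ is a section of $q$ transversal to $Y$, then $\tau[Y]=\pm[\sigma^{-1}Y]$.
\end{lemma}
\begin{proof}
We regard $\sigma$ as a section of $\widehat\SV$ with $\lambda(\sigma)=1$. Its image $\bar\sigma$ in $\SQ$ vanishes exactly along $\sigma(B)\subset J$, and does so transversally.

Near a point of $D$, choose a basis $\bar\sigma,e_2,\ldots,e_r$ of $\SQ|_W$ such that $e_2,\ldots,e_r$ map to zero in $\SO_D$. If $d$ is a local equation of $D$, then $d\bar\sigma,e_2,\ldots,e_r$ is a basis of $\SQ_D$. Thus $\bar\sigma$ is a section of $\SQ_D\otimes\SO(D)$ that vanishes nowhere on $D$. Away from $D$ this bundle is $\SQ$. So the section is transversal, and its zero locus is $\sigma^{-1}Y$ with the restricted orientation. Now apply Lemma \ref{lem:euler}(A).
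\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hi}]
Assume that $r$ is even. After base change along $q$, the affine bundle acquires the diagonal section. The cycle $Y\times_BJ\to J\times_BJ$ is transversal to the diagonal, with preimage $Y$. By Lemmas \ref{lem:tau} and \ref{lem:section}, we get $q^*\tau=\pm\id$.

Next let $Z\to B$ be a cycle. The Euler sequence gives $\omega_{P/B}\otimes\det\SQ=\SO(-r)$, which is a square. So the orientation of $q^*Z$ is unramified on the completion $P\times_BZ$, and
\[\tau q^*[Z]=e(P\times_BZ,\SQ).\]
Multiplying the extension class of $\widehat\SV$ by a linear form gives an extension of $\SO$ by $\SV\boxtimes\SO(1)$ on $B\times\PP^1$. We arrange that it is $\widehat\SV$ at $t=1$ and is split at $t=0$. Pull its projective bundle back to $Z\times\PP^1$, and orient it by the same Euler sequence and the form $dt/(t(t-1))$. Lemma \ref{lem:euler}(B), applied to the universal quotient bundle, shows that $\tau q^*[Z]$ is unchanged when $\widehat\SV$ is replaced by $\SV\oplus\SO$. In the split case it is $\pm[Z]$ by Lemma \ref{lem:section}. This proves (A) for even rank, and (B) then follows from Lemma \ref{lem:section}.

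If $r$ is odd, then $J\times\A^1\to B$ has even rank. Hence $q^*$ is injective for every affine bundle, and in particular for $J\times\A^1\to J$. This forces $q^*$ to be surjective as well. For (B), apply the even case to $Y\times\A^1$ and the section $(\sigma,0)$.
\end{proof}

\section{The Pontryagin--Thom construction}\label{sec:pt}

\begin{definition}
Let $\xi\in K(B)$ have rank $n$. A \emph{$\xi$-framed subvariety} of $B$ is a closed subvariety $i\colon Z\to B$ with a path in $K(Z)$ from its normal bundle $\nu$ to $\xi|_Z$. It defines a class $\langle Z\rangle=i_*(1)\in\pi^\xi(B)$. The determinant of the path makes $Z$ a cycle, with class $[Z]\in\Omega^n(B,\det\xi)$.
\end{definition}

By construction $\theta[Z]=\pm u\langle Z\rangle$. Our goal here is to attach cycles to arbitrary cohomotopy classes.

\begin{theorem}\label{thm:pt}
Let $\alpha\in\pi^\xi(B)$. Let $j\colon U\to B$ be an open immersion that is an affine morphism, possibly with $U$ empty. Suppose that $j^*\alpha=\langle Z\rangle$ for a $\xi$-framed subvariety $Z$ of $U$. Then there is a class $a\in\Omega^n(B,\det\xi)$ with
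\[\theta(a)=\pm u(\alpha)\qquad\text{and}\qquad j^*a=\pm[Z].\]
\end{theorem}

\subsection{Morphisms to quadrics}
Let $m\ge3$. Consider
\[Q=\{(x,y,z)\in\A^m\times\A^m\times\A^1: x\cdot y=z(1-z)\},\qquad\Pi=\{x=0,\ z=0\}\cong\A^m.\]
The coordinates $x_1,\ldots,x_m$ trivialize the normal bundle of $\Pi$ in $Q$.

A closed subvariety $Z\subset S$ of codimension $m$ with trivialized normal bundle has a collapse map
\[c_Z\colon S\to S/(S-Z)\simeq T^m\wedge Z_+\to T^m\]
in the unstable motivic homotopy category. Its stable class is $\langle Z\rangle$. Collapse maps are compatible with transversal pullback. We need two results.
\begin{enumerate}[label={\rm(Q\arabic*)}]
\item The variety $Q-\Pi$ is $\A^1$-contractible \cite[Theorem 3.1.1]{ADF}. Hence $c_\Pi\colon Q\to T^m$ is an equivalence.
\item If $S$ is an affine variety, every map $S\to Q$ in the motivic homotopy category is represented by a morphism. Two morphisms represent the same map if and only if they are joined by a chain of morphisms $S\times\A^1\to Q$ \cite[Theorem 4.2.2]{AHW}.
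\end{enumerate}

\begin{lemma}\label{lem:quadric}
Let $S$ be an affine variety. To each map $\gamma\colon S\to T^m$ in the motivic homotopy category one can assign a class $\Psi(\gamma)\in\Omega^m(S,\SO)$, compatibly with restriction to affine open subsets, such that $\theta\Psi(\gamma)=\pm u(\gamma)$ and $\Psi(c_Z)=\pm[Z]$.
\end{lemma}
\begin{proof}
Define $\mu\colon Q\times\A^m\to Q$ by
\[\mu(x,y,z;v)=(x',y',z')=\big(x+(1-z)^2v,\ (1-v\cdot y)y,\ z+(1-z)\,v\cdot y\big).\]
We have $1-z'=(1-z)(1-v\cdot y)$, and therefore
\[z'(1-z')=(1-v\cdot y)\big(x\cdot y+(1-z)^2v\cdot y\big)=x'\cdot y'.\]
So $\mu$ does land in $Q$, and it is the identity for $v=0$. Where $z'=0$, the function $1-z$ is invertible, and so is $\partial x'/\partial v$. It follows that $\mu\circ(g\times\id)$ is transversal to $\Pi$ for \emph{every} morphism $g\colon S\to Q$. Let $\Gamma_g\subset S\times\A^m$ be the preimage of $\Pi$, with its induced framing.

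Choose $g$ with $c_\Pi g=\gamma$. By Theorem \ref{thm:hi}(A), there is a unique class $\Psi(\gamma)$ whose pullback to $S\times\A^m$ is $[\Gamma_g]$. For a homotopy $h\colon S\times\A^1\to Q$, the cycle $\Gamma_h$ is transversal to $t=0$ and $t=1$, with fibres $\Gamma_{h_0}$ and $\Gamma_{h_1}$. By Theorem \ref{thm:hi}(B) and (Q2), the class $\Psi(\gamma)$ is thus independent of $g$. Compatibility with restriction is clear. Since $\mu$ is homotopic to the projection, $\langle\Gamma_g\rangle$ is the pullback of the stable class of $\gamma$. This gives $\theta\Psi(\gamma)=\pm u(\gamma)$.

Finally, let $I$ be the ideal of $Z$, and lift the given basis of $I/I^2$ to $f_1,\ldots,f_m\in I$. By Nakayama's lemma there is $e\in I$ with $(1-e)I\subset(f_1,\ldots,f_m)$. Then $I=(f_1,\ldots,f_m,e)$ and $e(1-e)=\sum f_iy_i$ for some functions $y_i$. The morphism $g=(f,y,e)\colon S\to Q$ is transversal to $\Pi$, and its preimage is $Z$ with the given framing. Hence $c_\Pi g=c_Z$. Moreover, $\Gamma_g$ is transversal to $v=0$ with fibre $Z$. Theorem \ref{thm:hi}(B) gives $\Psi(c_Z)=\pm[Z]$.
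\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pt}]
By Theorem \ref{thm:hi}, we may replace $B$ by an affine bundle and assume that it is affine. Then $U$ and $Z$ are affine too. Choose a vector bundle $V$ on $B$ and a path $\xi+V\simeq m$ in $K(B)$. This identifies $\pi^\xi(B)$ with the group of stable maps $\Th(V)\to T^m$. The spaces $\Th(V)$ and $\Th(V|_U)$ are compact, so stable maps out of them are the colimit of the unstable maps between $T$-suspensions \cite[Theorem 5.2]{Voe}. After adding trivial summands to $V$, we may therefore assume the following.
\begin{itemize}
\item The path $\nu+V|_Z\simeq m$ comes from an isomorphism $\nu\oplus V|_Z\cong\SO^m$. This is possible because $Z$ is affine, so that $K_1(Z)$ is represented by invertible matrices.
\item The class $\alpha$ is represented by an unstable map $\alpha_0\colon\Th(V)\to T^m$.
\item The restriction of $\alpha_0$ to $\Th(V|_U)$ is the map induced by the collapse onto $Z\subset V|_U$.
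\item The rank $\rho$ of $V$ is odd, and $m\geq3$.
\end{itemize}

Let $p\colon P=\PP(V\oplus\SO)\to B$ be the projection and let $\iota\colon B\to P$ be the zero section. Let $\gamma$ be the composite of the collapse $P\to\Th(V)$ with $\alpha_0$. Its stable class is $\iota_*\alpha$, and its restriction to $P|_U$ is $c_{\iota(Z)}$. Choose an affine bundle $J\to P$ with affine total space. Then $J|_U$ is affine as well. Lemma \ref{lem:quadric} on $J$, together with Theorem \ref{thm:hi}, yields a class $b\in\Omega^m(P,\SO)$ such that
\[\theta(b)=\pm\iota_*u(\alpha),\qquad b|_{P|_U}=\pm\iota_*[Z].\]

The chosen path trivializes $\det\xi\otimes\det V$. Also $\omega_p=\det V^{-1}\otimes\SO(-\rho-1)$, and $\rho+1$ is even. So $\omega_p\otimes\det\xi$ is oriented, and $a:=p_*b\in\Omega^n(B,\det\xi)$ is defined. On the zero section, $\SO(1)$ is canonically trivial and the formula for $\omega_p$ becomes $\iota^*\omega_p=\omega_\iota^{-1}$. Thus $p_*\iota_*=\pm\id$ in both $\Omega$ and $\E$, and $a$ has the required properties.
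\end{proof}

\begin{corollary}\label{cor:null}
Let $Z$ be a $\xi$-framed subvariety of $B$. If $\eta\langle Z\rangle=0$, then $[Z]=0$.
\end{corollary}
\begin{proof}
Put $\xi'=\xi+1-\SO(1)$ on $B\times\PP^1$. By (H1), the spectrum $\Th(B\times\PP^1;-\xi')$ is the cone of $\eta$ on $\Th(B;-\xi)$. So $\langle Z\rangle$ extends to a class $\alpha\in\pi^{\xi'}(B\times\PP^1)$. By homotopy invariance, $\alpha$ restricts to $\langle Z\times\A^1\rangle$ on $B\times\A^1$.

Theorem \ref{thm:pt} provides a cycle $Y$ over $(B\times\PP^1,\det\xi\otimes\SO(-1))$ whose class restricts to $\pm[Z\times\A^1]$. By generic smoothness, $Y\to\PP^1$ is smooth over some $t\in\A^1(k)$. Theorem \ref{thm:hi} gives $[Y_t]=\pm[Z]$.

On the other hand, $Y$ carries an orientation of $\omega_{Y/B}\otimes\SO(3)\otimes\det\xi^{-1}$, and hence of $\omega_{Y/B}(Y_t)\otimes\det\xi^{-1}$. After rescaling by a constant, this makes $Y\to B$ a bordism with boundary $Y_t$.
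\end{proof}

\section{Geometric description of special linear cobordism}

\subsection{Projective approximations}
We need to classify oriented virtual bundles by actual morphisms to projective varieties. This is possible at the cost of a factor $\PP^\infty$, which disappears when $\eta$ is inverted.

\begin{lemma}\label{lem:tower}
Let $Y$ be a variety and let $\zeta_Y\in\SK(Y)$. There are closed immersions $G_1\to G_2\to\cdots$ of projective varieties and compatible points $\zeta_i\in\SK(G_i)$ with the following properties.
\begin{enumerate}
\item The spectrum $F=\operatorname{colim}\Th(G_i;\zeta_i)$ is $\MML\wedge\PP^\infty_+$, and the Thom classes induce an equivalence $F[\eta^{-1}]\simeq\E$.
\item There is an immersion $h\colon Y\to G_1$ with $h^*\zeta_1\simeq\zeta_Y$ in $\SK(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in K_0(Y)$ be the class of rank zero that corresponds to $\zeta_Y$ under Lemma \ref{lem:mml}(A). Let $A$ be very ample. Every vector bundle is a quotient of some $(A^{-a})^{\oplus r}$, so we can write $x=[V']-r[A^{-a}]$ with $V'$ a bundle of rank $r$. Choose $b$ such that $V=V'\otimes A^b$ is globally generated. Then
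\[x=([V]-r)[A^{-b}]+r([A^{-b}]-[A^{-a}]).\]
The formula $(y,N)\mapsto\big(y\otimes N^{-b}+r(N^{-b}-N^{-a}),N\big)$ defines an automorphism of the presheaf $K^\circ\times\Pic$. Using it in the middle, we obtain a motivic equivalence
\[\Gr_\infty\times\PP^\infty\to K^\circ\times\Pic\xrightarrow{\simeq}K^\circ\times\Pic\xrightarrow{\simeq}\SK\times\Pic.\]
Let the $G_i$ be an exhausting sequence of products of a Grassmannian and a projective space, and let $\zeta_i$ be the induced points of $\SK$. Applying $\mathrm M$ and (H2) gives (A). Generating sections of $V$ and of $A$ define an immersion $h$, with values in $G_1$ if that is large enough. The formula for $x$ gives (B).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $\lambda=L+n-1\in K(X)$. For a sequence as in Lemma \ref{lem:tower}, put $\xi_i=\lambda+\zeta_i+T_{G_i}$, and let $p\colon X\times G_i\to X$ be the projection. Compactness and \eqref{eq:dual} give
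\begin{equation}\label{eq:colim}
F^\lambda(X)=\operatorname{colim}_i\pi^{\xi_i}(X\times G_i),
\end{equation}
where the transition maps are pushforwards. The orientation of $\det\zeta_i$ identifies $\det\xi_i$ with $L\otimes\omega_{G_i}$ modulo squares. Under this identification, the map $F^\lambda(X)\to\E^n(X,L)$ is $\pm p_*u$ on the $i$-th term.

\emph{Surjectivity.} Choose any such sequence. By Proposition \ref{prop:eta}, every element of $\E^n(X,L)$ has the form $p_*u(\alpha)$ with $\alpha\in\pi^{\xi_i}(X\times G_i)$. Theorem \ref{thm:pt}, with $U$ empty, gives a class $a$ with $\theta(a)=\pm u(\alpha)$. Then $p_*u(\alpha)=\pm\theta(p_*a)$.

\emph{Injectivity.} Let $f\colon Y\to X$ be a cycle with $\theta[Y]=0$. The virtual bundle $\zeta_Y=-T_f-\lambda$ has rank zero and determinant $\omega_f\otimes L^{-1}$. So the orientation of $Y$ makes it a point of $\SK(Y)$. Apply Lemma \ref{lem:tower} to this point.

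The morphism $(f,h)\colon Y\to X\times G_i$ is a proper immersion, hence a closed immersion. Its normal bundle is
\[-T_f+T_{G_i}=\lambda+\zeta_Y+T_{G_i}\simeq\xi_i|_Y.\]
We obtain a $\xi_i$-framed subvariety $Y_i$ of $X\times G_i$. The path $h^*\zeta_i\simeq\zeta_Y$ lies in $\SK(Y)$, so it respects orientations, and therefore $p_*[Y_i]=\pm[Y]$.

The classes $\langle Y_i\rangle$ define one element $y$ of the colimit \eqref{eq:colim}. Its image in $\E^n(X,L)$ is $\pm\theta[Y]=0$. By Proposition \ref{prop:eta}, we have $\eta y=0$. By compactness, $\eta\langle Y_i\rangle=0$ for some $i$. Corollary \ref{cor:null} gives $[Y_i]=0$, and so $[Y]=0$. \qed

\subsection{Proof of Theorem \ref{thm:integral}}
In view of Theorem \ref{thm:main} and Lemmas \ref{lem:mml}(B) and \ref{lem:theta}, it suffices to show that every $x$ in the kernel of $\MML^\lambda(X)\to\E^\lambda(X)$ is an integral combination of classes of boundaries. By Proposition \ref{prop:eta}, we have $\eta x=0$. So $x$ lies in the image of the projection of $\MML/\eta$ onto its top cell $\Sigma^{2,1}\MML$. Consider the composite
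\[\delta\colon\MML\wedge\Th(\PP^\infty;\SO(1)-1)\to\MML\wedge\Th(\PP^\infty;2\SO(1)-1)\to\Sigma^{2,1}\MML\]
of the zero section of $\SO(1)$ and the Thom class of $2\SO(1)-2$. On $\PP^1$, the zero section is homotopic to a section with one simple zero. Hence $\delta$ restricts on $\MML/\eta$ to the projection onto the top cell, up to a unit. It follows that $x$ lies in the image of $\delta$.

By Lemma \ref{lem:mml}(C), the source of $\delta$ is $\mathrm M(K^\circ\times\Pic)=\MGL\wedge\PP^\infty_+$. Let $g\colon W\to X$ be a projective morphism of varieties of codimension $n-1$, and let $M$ be a line bundle on $W$. The pushforward along $g$ of the Thom class of $(-T_g-\lambda+1,M)\in(K^\circ\times\Pic)(W)$ is an element
\[\{W,M\}\in(\MGL\wedge\PP^\infty_+)^{\lambda-1}(X).\]
These elements generate the group, by \eqref{eq:dual} and (H3) applied to the varieties $X\times\PP^N$.

The equivalence in Lemma \ref{lem:mml}(C) shows that $\delta\{W,M\}$ is the pushforward along $g$ of the Euler class of
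\[A=\omega_g\otimes L^{-1}\otimes M^{-2}.\]
Here $\omega_g\otimes A\otimes L^{-1}$ is oriented by $A\otimes M$. If $A$ is globally generated, it has a section with smooth zero divisor $D$. Then $(W,D)$ is a bordism, and $\delta\{W,M\}$ is the class of its boundary.

In general, let $N$ be ample on $W$. In the standard basis $\beta_j$ of the $\MGL$-homology of $\PP^\infty$, we have
\[\{W,M\otimes N^{-i}\}=\sum_jg_*\big(c_1(M\otimes N^{-i})^j\big)\beta_j.\]
Expand the right side by the formal group law in $c_1(M)$ and $c_1(N)$. By (H3), only monomials of degree at most $\dim W$ contribute. Their coefficients lie in the Lazard ring, which is torsion free. Using the logarithm, we see that these coefficients are polynomials in $i$ of degree at most $\dim W$. So the finite difference of order $\dim W+1$ of $i\mapsto\{W,M\otimes N^{-i}\}$ vanishes.

Thus $\{W,M\}$ is an integral combination of elements $\{W,M\otimes N^{-i}\}$ with $i$ as large as we wish. For large $i$, the bundle $A\otimes N^{2i}$ is globally generated, and the previous paragraph applies. \qed

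\subsection{Proof of Corollary \ref{cor:main}}
The product of a cycle and a bordism is a bordism. So products make $\Omega^*(k)$ a ring and $\Omega^*(X)$ a module over it. The map $\theta$ respects these structures, because pushforwards and Thom classes are compatible with external products.

(A) Bachmann and Hopkins \cite{BHop} proved that $\pi_*\MSL[\eta^{-1}]$ is a polynomial ring over $W(k)$, with one generator in each positive degree divisible by four. Multiplication by $\eta^d$ identifies $\pi_d\E$ with $\E^{-d}(k)$.

(B) Ananyevskiy \cite{AnaW} proved that the special linear orientation of Witt theory induces an isomorphism $\E^*(X)\otimes_{\E^*(k)}W^*(k)\cong W^*(X)$. The ring $W^*(k)$ is a Laurent polynomial ring over $W(k)=\Omega^0(k)$ on the periodicity element of degree four. This gives the statement about generators.

(C) After inverting $2$ and $\eta$, real realization is an equivalence from $\SH(\mathbb R)$ to the category of spectra with $2$ inverted \cite{Bac}. It takes $\MSL$ to $\mathrm{MSO}$ \cite{BHop} and $S^{2n,n}$ to $S^n$. \qed

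\end{document}
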